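\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem*{thma}{Theorem A}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}\newcommand{\A}{\mathbf A}\newcommand{\e}{\mathbf e}
\newcommand{\N}{\mathrm N}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}\,}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}
\newcommand{\fp}{\mathfrak p}\newcommand{\ft}{\mathfrak t}\newcommand{\fn}{\mathfrak n}
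\newcommand{\fd}{\mathfrak d}\newcommand{\fH}{\mathfrak H}\newcommand{\fD}{\mathfrak D}
\newcommand{\bs}{\backslash}\newcommand{\ol}{\overline}

\title[Factorization of $p$-adic Rankin $L$-functions]{The factorization of $p$-adic Rankin $L$-functions for Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Dasgupta proved that the $p$-adic Rankin $L$-function of an ordinary elliptic modular form with itself is the product of the symmetric square $p$-adic $L$-function and a Kubota--Leopoldt $p$-adic $L$-function. We prove this factorization for Hilbert modular forms over a totally real field $F$, for odd primes $p$ unramified in $F$ at which Leopoldt's conjecture holds. The result is therefore unconditional when $F$ is abelian over $\Q$. In place of units and Beilinson--Flach elements, we use a comparison of two trace formulae and a congruence between CM forms and Eisenstein series in weight one.
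\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In \cite{Das}, Dasgupta proved a conjecture of Citro \cite{Cit}: the decomposition $L(f\otimes f,s)=L(\mathrm{Sym}^2f,s)L(\psi,s-k+1)$ for an ordinary elliptic newform $f$ of weight $k$ and character $\psi$ persists for $p$-adic $L$-functions. The left side has no critical values, so this cannot be checked by interpolation. We prove here the corresponding formula for Hilbert modular forms.

Let $F$ be a totally real field of degree $d$ and let $p$ be an odd prime unramified in $F$. Fix an isomorphism $\iota_p:\C\simeq\C_p$. Let $\pi$ be a unitary cuspidal representation of $\GL_2(\A_F)$ generated by a holomorphic form of weight $k=(k_\sigma)$, where the $k_\sigma\ge3$ have the same parity. Assume that $\pi$ is unramified and ordinary at $p$. For $\fp\mid p$, order the Satake parameters $\alpha_\fp,\beta_\fp$ so that $\rho_\fp=\beta_\fp/\alpha_\fp$ has positive valuation. Let $\chi$ be a totally even or totally odd ray class character of $F$, unramified at $p$. We regard integers as points of $\cW=\mathrm{Hom}(\Z_p^\times,\C_p^\times)$. Let $\cW_\chi$ be the half of $\cW$ containing the integers $r$ with $\chi_\sigma(-1)=(-1)^{r-1}$.

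Three $p$-adic $L$-functions are attached to these data. The Deligne--Ribet function \cite{DR} is the meromorphic function on $\cW_\chi$ with
\[L_p(1-b,\chi)=\prod_{\fp\mid p}(1-\chi(\fp)\N\fp^{b-1})\cdot L(1-b,\chi)\qquad(b\ge2,\ 1-b\in\cW_\chi).\]
The adjoint, or twisted symmetric square, function (\emph{cf.} \cite{Ros}) is determined on a Hida family by its values at the critical integers $r\in\cW_\chi$ with $2\le r<\min k_\sigma$. We normalize them as
\begin{equation}\label{E:Ad}
L_p(\Ad\pi\otimes\chi,r)=2^{-d}\,\mathfrak E(r)\prod_\sigma\Gamma_\C(r)\Gamma_\C(r+k_\sigma-1)\cdot\frac{L(r,\Ad\pi\otimes\chi)}{\Lambda(1,\Ad\pi)},
\end{equation}
\[\mathfrak E(r)=\prod_{\fp\mid p}\frac{(1-\chi(\fp)\rho_\fp\N\fp^{-r})(1-\chi(\fp)^{-1}\N\fp^{r-1})(1-\chi(\fp)^{-1}\rho_\fp\N\fp^{r-1})}{(1-\rho_\fp)(1-\rho_\fp\N\fp^{-1})}.\]
Finally, Hida \cite{Hi91} constructed a $p$-adic Rankin $L$-function for a pair of families, which interpolates critical values when the two weights differ. We write $L_p(\pi\times\pi^\vee\otimes\chi,s)$ for its restriction to the diagonal; the definition is recalled in \S\ref{SS:Rankin}. The analogue of Dasgupta's theorem is the following.

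\begin{conj}\label{C:main}
As $\pi$ varies in a Hida family and $s$ varies in $\cW_\chi$,
\begin{equation}\label{E:main}
L_p(\pi\times\pi^\vee\otimes\chi,s)=L_p(s,\chi)\cdot L_p(\Ad\pi\otimes\chi,s).
\end{equation}
\end{conj}

For $F=\Q$ this is the theorem of \cite{Das}, extended to finite slope by Arlandini and Loeffler \cite{AL}. Both proofs compare Beilinson--Flach elements with cyclotomic elements in a one-dimensional space, and these tools are not available for $F\ne\Q$. B\"uy\"ukboduk and Sakamoto \cite{BS} proved the analogue of \eqref{E:main} for characteristic ideals of CM families over $F$. They also record that, even for CM families, the analytic identity was out of reach for $F\neq\Q$. Our result is the following.

\begin{thma}
Assume Leopoldt's conjecture for $F$ and $p$. Then \eqref{E:main} holds at every integer $s=r\in\cW_\chi$ with $2\le r\le\min k_\sigma-3$.
\end{thma}

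These points are Zariski dense, so Conjecture \ref{C:main} follows; see Corollary \ref{C:family}. The tame level, the central character and the class number of $F$ are arbitrary, and the weight need not be parallel. By Brumer's theorem \cite{Bru}, the result is unconditional for abelian $F$, in particular for all real quadratic fields. For general $F$ we do not remove Leopoldt's conjecture. It enters only through Lemma \ref{L:limits}(1). The proof has two parts.

\subsection*{Two trace formulae}
The complex Rankin $L$-values are diagonal matrix coefficients of multiplication by a real analytic Eisenstein series $E_r$ of weight zero. The $p$-adic ones are diagonal coefficients of multiplication by a $p$-adic Eisenstein series $\cE_r$. We compose each operator with a Hecke operator and $U_p^n$ and take the trace. The $p$-adic trace is computed by a formula of Dwork--Monsky type \cite{Mon}, and the complex trace by the method of Zagier and Jacquet \cite{Zag,JZ} (see \cite{ST} for Hilbert modular forms). Both are sums over the same CM points, and the weights in the two sums agree in the limit $n\to\infty$. Theorem A is thus reduced to comparing the sums of $\cE_r$ and $E_r$ over each torus orbit of CM points.

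\subsection*{Convolutions with CM forms}
The comparison we need, Theorem \ref{T:toric}, is a form of Gross's factorization \cite{Gro} of the Katz $p$-adic $L$-function, and we prove it in \S\ref{S:CM}. The argument takes place at the weight one Eisenstein point of a CM family, which was studied over $\Q$ in \cite{BDP}. As in Darmon--Dasgupta--Pollack \cite{DDP}, we multiply a form of weight one by an Eisenstein series tending to $1$. As in Chida--Hsieh \cite[\S3.4]{CH} and Betina--Hsieh \cite{BH}, we compute the CM coefficient of such a product by the Rankin--Selberg method, which goes back in this context to \cite{HT}. We then subtract a second product of Eisenstein series with the same constant terms. The CM coefficient of each product has a pole, while the suitably normalized CM coefficient of a cusp form is bounded (Proposition \ref{P:bounded}). The two residues must therefore agree.

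In \S\ref{S:comparison} we specialize to $F=\Q$ and check the constants in an example.

\subsection*{Notation and convention}
Let $O$, $\fd$ and $D_F$ be the ring of integers, different and discriminant of $F$. Let $\A_f$ and $\A^p$ be the finite and prime-to-$p$ finite adeles. Haar measures on finite ideles give the maximal compact subgroup volume $1$. We write $\chi(\mathfrak q)$ for the value of $\chi$ at a uniformizer. The symbol $L$ denotes a finite $L$-function, $L^S$ omits the Euler factors above $S$, and $\Lambda$ is the completed $L$-function. Put $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$.

For $x\in\C^d$ and $k\in\Z^d$ put $x^k=\prod x_\sigma^{k_\sigma}$, $|k|=\sum k_\sigma$ and $\e(x)=\exp(2\pi i\sum x_\sigma)$. An integer exponent is regarded as a parallel vector. On $\fH^d$ we use the measure $d\mu=y^{-2}dx\,dy$. Let $\cO$ be the ring of integers of $\C_p$. Limits and boundedness of numbers and of $q$-expansions are always meant $p$-adically, through $\iota_p$.

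\section{$p$-adic modular forms and Eisenstein series}
\subsection{$p$-adic Hilbert modular forms}\label{SS:forms}
A weight is a pair $(k,v)$ with $k+2v$ parallel; for parallel $k$ we take $v=0$ unless stated otherwise. A modular form is a function on $(\C\smallsetminus\R)^d\times\GL_2(\A_f)$, holomorphic and smooth in the usual sense, such that
\[f(\gamma z,\gamma h)=j(\gamma,z)^k(\det\gamma)^vf(z,h)\qquad(\gamma\in\GL_2(F)).\]
Suppose that $f$ has level prime to $p$. Then $f$ is determined by its expansions $\sum a(\xi,f,h)\e(\xi z)$ for $z\in\fH^d$ and $h\in\GL_2(\A^p)$. We call $f$ \emph{integral} if all these coefficients lie in $\cO$. A sequence of forms is \emph{bounded} if it has fixed level and becomes integral after multiplication by a fixed power of $p$.

Let $\cG$ be the quotient of $\GL_2(\A^p)$ by the closure of the totally positive units $O_+^\times$. For a neat compact open subgroup $\cK\subset\cG$, let $Y_\cK$ be the Hilbert modular variety of level $\cK$. The point $(z,h)$ corresponds to $\C^d/\Lambda_h$, where $\Lambda_h=F^2\cap\widehat O^2h^{-1}$ is embedded by $u\mapsto u(z)=u_1z+u_2$. The ordinary locus in the minimal compactification is an affine formal scheme over $\cO$. Let $A=A_\cK$ be its ring of functions and let $V_k=V_k(\cK)$ be the module of $p$-adic cusp forms of weight $(k,v)$. We use the following standard facts; see \cite{Kat} and \cite[Chapter 4]{Hi04}.

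\begin{enumerate}
\item[(a)] The $q$-expansion principle holds, and $\cG$ preserves integrality. The module $V_k/p^m$ is the increasing union of the free direct summands $\Fil_j$ $(j\gg0)$ obtained by reducing integral cusp forms of weight $(k+j(p-1)p^{m-1},v)$. The ring $A/p^m$ is filtered in the same way. The associated Rees algebra and Rees module are finitely generated.
\item[(b)] Division by the canonical subgroup defines an endomorphism $\Fr$ commuting with $\cG$. We transport level structures along the \'etale isogeny $\Fr(x)\to x$. Up to an automorphism coming from $\cG$, $\Fr$ lifts the Frobenius. Its normalized trace $U$ satisfies $U(\Fr^*a\cdot f)=a\,Uf$.
\item[(c)] On forms of Iwahori level $I$ at $p$, we have $U=p^{-d-|v|}[I\,\mathrm{diag}(p,1)I]$. The spherical operator $T(p^n)$, normalized in the same way, preserves integrality and is congruent to $U^n$ modulo $p^{\min k_\sigma-1}$. Put $e=\lim U^{n!}$. If all $k_\sigma\ge3$, then $eV_k[1/p]=eS_k(\cK I)$.
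\item[(d)] Let $\delta$ be the product of the Maass--Shimura operators, and let $\theta$ be the $p$-adic operator multiplying $a(\xi)$ by $\N\xi$. Let $x$ be an ordinary CM point whose order is maximal at $p$. If $f$ and $f'$ have parallel weights $k$ and $k+2j$ and $f'(x)\ne0$, then $(\delta^jf/f')(x)=(\theta^jf/f')(x)$ \cite[Theorem 2.6.7]{Kat}.
\end{enumerate}

The next lemma is proved by the argument of Anderson \cite{And}.

\begin{lm}\label{L:nuclear}
There is a constant $c$, depending on $k$, $\cK$ and $m$, such that $U(\Fil_j)\subset\Fil_{\lfloor j/p\rfloor+c}$.
\end{lm}
\begin{proof}
Choose homogeneous generators $x_i$ of the Rees algebra defined over $\Z_p$. Modulo $p^m$, and up to the automorphism in (b), we have $x_i^{p^m}=\Fr^*(x_i^{p^{m-1}})$. So a monomial of degree $j$ is the product of $\Fr^*a$, with $a$ of degree at most $j/p$, and one of finitely many monomials. Now use (b) and the finite generation of the Rees module.
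\end{proof}

In particular $eV_k$ has finite rank. Suppose that an operator $B$ shifts each filtration by a bounded amount, as Hecke operators and elements of $A$ do. Then for $n\ge1$ the trace of $U^nB$ on $\Fil_j$ is independent of $j\gg0$. These traces define $\Tr(U^nB\mid V_k)\in\cO$. This trace is invariant under cyclic permutation of the factors, and $\Tr(U^{n!}B)\to\Tr(eB)$.

\subsection{Eisenstein series}
Fix an integer $r\ge2$ in $\cW_\chi$. From now on $w$ runs through the sequence $3\cdot N!$, $N\to\infty$, and
\[a=r+2w/3,\qquad b=1-r+w/3,\qquad\text{so that }a+b-1=w.\]
For every algebraic $p$-adic unit $x$ we have $x^{w/3}\to1$.

Put $\varkappa_k=(\Gamma(k)/(-2\pi i)^k)^d$. Let $\Phi$ be a Schwartz function on $\A_f^2$ whose $p$-component is the characteristic function of $O_p^2$. Let $\nu$ be a ray class character, unramified at $p$, of the parity of an integer $k\ge3$. Define
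\[G_k(\nu,\Phi)(z,h)=\varkappa_k\sum_{u\in F^\times\bs(F^2\smallsetminus0)}u(z)^{-k}\int_{\A_f^\times}\Phi(tuh)\nu(t)|t|^kd^\times t.\]
By Poisson summation, its constant term is the term $u=(0,1)$, and for $\xi\gg0$
\begin{equation}\label{E:FC}
a(\xi,G_k(\nu,\Phi),h)=\xi^{k-1}\int_{\A_f^\times}\widetilde\Phi_h(t,\xi/t)\nu(t)|t|^{k-1}d^\times t.
\end{equation}
Here $\widetilde\Phi_h$ is the Fourier transform of $u\mapsto\Phi(uh)$ in the second variable. For fixed $h\in\GL_2(\A^p)$, this is a finite sum of terms $c\cdot\N(\xi t^{-1}O)^{k-1}$. In each term $t$ and $\xi/t$ are integral at $p$, and $c$ lies in a fixed finite set. Hence the non-constant coefficients are bounded as $k$ varies.

Put $E_{a,b}=\chi(\det h)|\det h|^{1-b}\delta^{b-1}G_{a-b+1}(\chi^2,\Phi)$. This has weight $w$, and on $\fH^d$ it equals
\begin{equation}\label{E:Eab}
\varkappa_a\,\chi(\det h)|\det h|^{1-b}(\bar z-z)^{1-b}\sum_u\frac{u(\bar z)^{b-1}}{u(z)^a}\int_{\A_f^\times}\Phi(tuh)\chi^2(t)|t|^{a-b+1}d^\times t.
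\end{equation}
Formula \eqref{E:Eab} also makes sense with $(r,1-r)$ in place of $(a,b)$. It then gives the value at $s=r$ of the Eisenstein series of weight zero
\[E_s(z,h)=\Big(\frac{\Gamma(s)}{\pi^s}\Big)^d\chi(\det h)|\det h|^s\sum_u\frac{y^s}{|u(z)|^{2s}}\int_{\A_f^\times}\Phi(tuh)\chi^2(t)|t|^{2s}d^\times t.\]
Let $\cE_{a,b}$ be defined like $E_{a,b}$, with $\theta$ in place of $\delta$. For $s\in\cW$, let $\cE_s$ be the $q$-expansion supported on the $\xi\gg0$ prime to $p$ with coefficients
\[\chi(\det h)|\det h|^s(\N\xi)^{s-1}\int_{(\A^p)^\times}\widetilde\Phi_h(t,\xi/t)\chi^2(t)|t|^{2s-1}d^\times t.\]
By \eqref{E:FC}, $\cE_{a,b}\to\cE_r$. Thus $\cE_r$ lies in $A[1/p]$ and vanishes at the cusps. The $\cE_s$ form Katz's Eisenstein measure in weight zero.

For a lattice $\Lambda\subset F^2$ with $\Lambda_p=O_p^2$, put
\[P_w(z,\Lambda)=\sum_{u\in F^\times\bs(F^2\smallsetminus0)}(\N\ft_u)^{-w}u(z)^{-w},\qquad\ft_u=\{\lambda\in F:\lambda u\in\Lambda\}.\]

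\begin{lm}\label{L:limits}
\textup{(1)} We have $|\varkappa_w\zeta_F(w)|_p\to\infty$, and the $q$-expansion of $P_w(\cdot,\Lambda)$ tends to $1$.

\textup{(2)} Let $\nu$ be a ray class character of the parity of $r$, unramified at $p$, and let $S$ be a finite set of primes not above $p$. Then
\[\varkappa_aL^S(a,\nu)\to\prod_{\fp\mid p}(1-\nu(\fp)^{-1}\N\fp^{r-1})\cdot\varkappa_rL^S(r,\nu)\neq0.\]
\end{lm}
\begin{proof}
We have $\varkappa_w\zeta_F(w)=2^{-d}D_F^{1/2-w}\zeta_F(1-w)$. By Colmez's residue formula \cite{Col} and Leopoldt's conjecture, the $p$-adic zeta function of $F$ has a pole at $1$. This gives the first assertion of (1). The series $P_w$ is $G_w(1,\mathbf 1_{\widehat\Lambda})/\varkappa_w\zeta_F(w)$, and its constant term $(\N\ft_{(0,1)})^{-w}$ tends to $1$. This gives the second assertion. For (2), apply the functional equation and the continuity of the Deligne--Ribet function of $\nu^{-1}$ at $1-r\ne1$.
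\end{proof}

By the $q$-expansion principle, $P_w$ trivializes the bundle of weight $w$ on the ordinary locus once $w$ is large. So if $(z_0,1)$ is an ordinary point and $f_w$ is a bounded sequence of forms of weight $w$, then
\begin{equation}\label{E:ratio}
\frac{P_w(z_0,\Lambda)}{P_w(z_0,\Lambda')}\to1\qquad\text{and}\qquad\frac{f_w(z_0,h)}{P_w(z_0,\Lambda)}\ \text{ is bounded}\quad(h\in\GL_2(\A^p)).
\end{equation}

\subsection{The $p$-adic Rankin $L$-function}\label{SS:Rankin}
We realize $\pi$, up to a twist by a power of $|\det|$, in forms of weight $(k,v)$. Let $f,f'$ be holomorphic vectors in $\pi$ of level prime to $p$, and put $Z(s)=\langle E_sf,f'\rangle$. By \cite{Jac},
\begin{equation}\label{E:Z}
Z(s)=Q(s)\frac{\Lambda(s,\pi\times\pi^\vee\otimes\chi)}{\Lambda(1,\Ad\pi)}.
\end{equation}
Here $Q(s)$ is a finite sum of terms $c\,\N\mathfrak a^s$ with $\mathfrak a$ prime to $p$, which accounts for the bad primes. For a given $r$, the data $f,f',\Phi$ can be chosen so that $Q(r)\neq0$.

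In the unitary normalization, let $V_\fp=\pi_\fp(\mathrm{diag}(p^{-1},1))$. The ordinary stabilization of $f$ is $f^\alpha=\prod_\fp(1-\N\fp^{-1/2}\beta_\fp V_\fp)f$. The $\pi$-component of $e(\cE_sf^\alpha)$ is $f_s^\alpha$ for a unique $f_s\in\pi$. Define
\[Z_p(s)=\langle f_s,f'\rangle,\qquad L_p(\pi\times\pi^\vee\otimes\chi,s)=Z_p(s)/Q(s).\]
This is Hida's construction \cite{Hi91} on the diagonal. With a form of smaller weight in place of $f$, and the Eisenstein measure taken in the complementary weight, the same expression gives critical values. We shall prove Theorem A for every choice of data with $Q(r)\ne0$.

\section{Rankin--Selberg convolutions with CM forms}\label{S:CM}
\subsection{Toric periods}\label{SS:toric}
Let $K/F$ be a CM extension in which all primes above $p$ split, with quadratic character $\varepsilon$ and relative different $\fD$. Let $\Sigma$ be a $p$-ordinary CM type. We embed $K$ in $\C^d$ by $\Sigma$, so that $\alpha^w=\prod_{\sigma\in\Sigma}\sigma(\alpha)^w$. Choose $z_0\in K\cap\fH^d$ with $O_pz_0+O_p=O_{K,p}$. Then $\delta_0=z_0-\bar z_0$ is a unit at $p$. Identify $F^2$ with $K$ by $u\mapsto u(z_0)$. The resulting torus $K^\times\subset\GL_2(F)$ fixes $z_0$, and $j(\alpha,z_0)=\alpha$. The points $(z_0,h)$ with $h\in\GL_2(\A^p)$ are ordinary. Write $P(\mathfrak a)=P_w(z_0,\mathfrak a)$ for ideals $\mathfrak a$ of $K$ prime to $p$, and put $P=P(O_K)$.

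Let $\mathscr P$ be the group of ideals $\alpha\ft O_K$ with $\alpha\in K^\times$ and $\ft$ an ideal of $F$. Let $\mathscr H$ be the finite quotient of the group of all ideals of $K$ by $\mathscr P$. Choose an integer $m_0\ge1$ and an unramified Hecke character $\psi_0$ with $\psi_0(\alpha\ft O_K)=(\bar\alpha/\alpha)^{m_0}$. Put $\psi=\psi_0^{w/2m_0}$. Then $\psi(\mathfrak a)\to1$ for $\mathfrak a$ prime to $p$.

Fix $h\in\GL_2(\A^p)$. Let $S$ be a finite set of primes of $F$, not above $p$, containing those ramified in $K$ or for $\chi$. We also require that, outside $S$, the function $t\mapsto\Phi(th)$ be the characteristic function of $\widehat O_K$. Put $\chi_K=\chi\circ\N_{K/F}$ and $[K]=\A_f^\times K^\times\bs\A_{K,f}^\times$. For a character $\eta$ of $\mathscr H$, put
\[\cL_\eta=\varkappa_a\,L^S(a-w/2,\psi\eta\chi_K)/P.\]

\begin{lm}\label{L:toric}
Each $\cL_\eta$ converges. Moreover, there is a number $J$ such that
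\[\int_{[K]}\cE_r(z_0,th)\,dt=J\cdot\lim\cL_1,\qquad\int_{[K]}E_r(z_0,th)\,dt=J\cdot\varkappa_rL^S(r,\chi_K).\]
\end{lm}
\begin{proof}
In \eqref{E:Eab}, $u$ runs over $K^\times/F^\times$. Unfolding gives a Tate integral:
\[\int_{[K]}E_{a,b}(z_0,th)\,\psi\eta(t)|t|^{w/2}dt=J_{w,\eta}\cdot\varkappa_aL^S(a-w/2,\psi\eta\chi_K),\]
\[J_{w,\eta}=(-\delta_0)^{1-b}\chi(\det h)|\det h|^{1-b}\int_{K_S^\times}\Phi(th)\,\psi\eta\chi_K(t)|t|^{a-w/2}d^\times t.\]
The same formula holds for $(r,1-r)$, with $w=0$ and $\psi=1$. The last integral is a rational function of the numbers $\psi(\mathfrak Q)\N\mathfrak Q^{w/2-a}$, for $\mathfrak Q$ above $S$. These tend to $\N\mathfrak Q^{-r}$, where the rational function has no pole. Hence $J_{w,\eta}\to J_{0,\eta}$.

The integral over $[K]$ is a finite sum over representatives prime to $p$. By (d) and \eqref{E:ratio}, $E_{a,b}(z_0,th)/P\to\cE_r(z_0,th)$. Therefore
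\[J_{w,\eta}\cL_\eta\to\int_{[K]}\cE_r(z_0,th)\eta(t)\,dt.\]
Choosing $\Phi(\cdot\,h)$ at $S$ to be the characteristic function of a small neighbourhood of $1$ makes $J_{0,\eta}\ne0$. So $\cL_\eta$ converges. For general $\Phi$, take $J=J_{0,1}$.
\end{proof}

\subsection{Petersson products with theta series}
In the rest of this section we work with forms on $\fH^d\times\SL_2(\A_f)$, that is, with classical forms for congruence subgroups $\Gamma\subset\SL_2(F)$. For small levels prime to $p$, these are the forms on the neutral component of $Y_\cK$, so \S\ref{SS:forms} applies. We use the $\SL_2(\A_f)$-invariant Petersson product.

Let $\varphi$ be a Schwartz function on $\A_{K,f}$ whose $p$-component is the characteristic function of $O_{K,p}$. The theta series
\[\theta_w(\varphi)=\sum_{\alpha\in K}\varphi(\alpha)\alpha^w\e(\alpha\bar\alpha\tau)\]
has weight $w+1$ and level prime to $p$. It is equivariant in $\varphi$ for the Weil representation $\omega$. We also use $\theta_0(\varphi)$, which has weight one.

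\begin{lm}\label{L:kernel}
Fix $\Gamma$, $\varphi$ and $\varphi'$. Then $\langle f\theta_0(\varphi'),\theta_w(\varphi)\rangle/P^2$ is bounded as $w$ varies and $f$ runs over the integral cusp forms of weight $w$ and level $\Gamma$.
\end{lm}
\begin{proof}
We express the product as a value of the theta lift of $f$ to $\mathrm O(2,2)$; compare \cite[\S14]{Bor}. For $X\in M_2(F)$ with rows $u,u'$, put $\ell_X(z_1,z_2)=u(z_1)-z_2u'(z_1)$. At each real place,
\[|\ell_X(z_1,\bar z_2)|^2-|\ell_X(z_1,z_2)|^2=4y_1y_2\det X.\]
Hence $X\mapsto(\alpha,\beta)=\delta_0^{-1}(\ell_X(z_0,z_0),\ell_X(z_0,\bar z_0))$ identifies $M_2(F)$ with $K^2$. It identifies $\det X$ with $\beta\bar\beta-\alpha\bar\alpha$, and $M_2(O_p)$ with $O_{K,p}^2$. Put $\Psi(X)=\ol{\varphi(\alpha)}\varphi'(\beta)$ and $t=\operatorname{Im}\tau$, and define
\[\vartheta=\sum_X\Psi(X)\Big(\frac{\ol{\ell_X(z_1,z_2)}}{y_1y_2}\Big)^w\e\Big(\frac{\tau|\ell_X(z_1,\bar z_2)|^2-\bar\tau|\ell_X(z_1,z_2)|^2}{4y_1y_2}\Big),\]
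\[\Theta(z_1,z_2)=\int_{\Gamma\bs\fH^d}f(\tau)\,\vartheta\,t^{w+1}d\mu(\tau).\]
We may shrink $\Gamma$ so that this makes sense. Then $\Theta$ has weight $w$ in each variable, for a fixed level prime to $p$. Up to a fixed volume,
\[\Theta(z_0,z_0)=(4/\delta_0)^w\langle f\theta_0(\varphi'),\theta_w(\varphi)\rangle.\]

Apply Poisson summation to the row $u$. At each real place the Fourier transform is a Gaussian integral against an antiholomorphic polynomial. The result is
\[t^{w+1}\vartheta=\sum_{Y\in M_2(F)}\widehat\Psi(Y)\,\e(nz_2)\,y_2\Big(\frac{\bar j}{y_1}\Big)^w(\tau-\ol{Yz_1})^w\exp\Big(-\pi\sum_\sigma\frac{y_2|j|^2|\tau-Yz_1|^2}{ty_1}\Big).\]
Here $n=\det Y$, $j=j(Y,z_1)$, and terms with $j=0$ are defined by continuity. The $p$-component of $\widehat\Psi$ is the characteristic function of $M_2(O_p)$. The group $\Gamma$ acts on $Y$ by left multiplication, and we unfold.

The term $Y=0$ vanishes. If $Y$ has rank one, its stabilizer is unipotent, and the integral vanishes because $f$ is cuspidal. Let $Y$ be invertible and consider one real place. If $n<0$ there, the exponential is radial about $\tau_0=\ol{Yz_1}$. The holomorphic function $f(\tau)(\tau-\tau_0)^w$ vanishes at $\tau_0$, so the integral is zero by the mean value property. If $n>0$, put $\tau_0=Yz_1$, $t_0=\operatorname{Im}\tau_0=ny_1/|j|^2$ and $\rho=|\tau-\tau_0|^2/tt_0$. The exponential is $\exp(-\pi y_2n\rho)$, and the hyperbolic disc $\rho\le\rho_0$ has area $\pi\rho_0$. By the mean value property, the local integral is
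\[y_2(\bar j/y_1)^w(2it_0)^wf(\tau_0)/(y_2n)=(2i)^wn^{w-1}j^{-w}f(\tau_0).\]
Up to a fixed constant, we obtain
\[\Theta(z_1,z_2)=(2i)^{wd}\sum_{n\gg0}\e(nz_2)\sum_{\substack{Y\in\Gamma\bs M_2(F)\\ \det Y=n}}\widehat\Psi(Y)\,n^{w-1}j(Y,z_1)^{-w}f(Yz_1).\]
The inner sum is a combination, with bounded coefficients, of prime-to-$p$ translates of $f$ followed by the usual Hecke operator at $p$. All these operators preserve integrality. So $\Theta$ is holomorphic with bounded $q$-expansion in both variables. It is therefore a sum of products $f_i(z_1)f_i'(z_2)$ of bounded forms, and the lemma follows from \eqref{E:ratio}.
\end{proof}

\begin{prop}\label{P:bounded}
Fix $\Gamma$ and $\varphi$. Then $\ell(H)=\langle H,\theta_w(\varphi)\rangle/P^2$ is bounded as $w$ varies and $H$ runs over the integral cusp forms of weight $w+1$ and level $\Gamma$.
\end{prop}
\begin{proof}
Consider the common zero locus in characteristic $p$ of the $\theta_0(\varphi')$, where $\varphi'$ is $\cO$-valued. It is closed and stable under $\SL_2(\A^p)$. It contains no cusp, since the constant term of $\theta_0(\varphi')$ at $\infty$ is $\varphi'(0)$ and $\SL_2(\A^p)$ is transitive on cusps. By Chai's theorem (\cite{Cha}; see also \cite{CO}), the $\SL_2(\A^p)$-Hecke orbit of an ordinary point of a Hilbert modular variety is Zariski dense. So the locus contains no ordinary point either. After shrinking $\Gamma$, we can therefore find finitely many $\theta_0(\varphi_i)$ of level $\Gamma$ with no common zero on the affine ordinary locus.

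The form $\theta_w(\varphi)$ is a sum of restrictions of vectors in automorphic inductions of Hecke characters of $K$. These characters have infinity type $w\Sigma$ and bounded conductor prime to $p$. Fix a sufficiently divisible integer $n_0$, and let $T$ be the Hecke operator at $p$ with Satake transform $\prod_\fp(\alpha_\fp^{n_0}+\beta_\fp^{n_0})$, normalized like $T(p^{n_0})$. It is a combination of double cosets of matrices of determinant $p^{n_0}$ that are congruent to $1$ modulo the level. Hence it is self-adjoint, preserves integrality, and is congruent to $U^{n_0}$ modulo $p$. It acts on $\theta_w(\varphi)$ by a scalar, which is a unit because $\Sigma$ is $p$-ordinary. So $|\ell(T^jH)|_p=|\ell(H)|_p$.

Since $p-1$ divides $w$, the reduction of $H$ lies in $V_1/p$. For suitable $j$, the reduction of $T^jH$ lies in $eV_1/p$, a finitely generated module independent of $w$. Each of its generators can be written as $\sum\theta_0(\varphi_i)\bar f_i$ with $\bar f_i\in V_0/p$. By (a), for large $w$ all these $\bar f_i$ lift to integral cusp forms of weight $w$. Thus
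\[T^jH=\sum_i\theta_0(\varphi_i)f_i+pH'\]
with $f_i$ and $H'$ integral cusp forms. For fixed $w$, the supremum $M$ of $|\ell(H)|_p$ is finite. Lemma \ref{L:kernel} now gives $M\le\max(C,|p|_pM)$ with $C$ independent of $w$. Hence $M\le C$.
\end{proof}

\subsection{Two products of Eisenstein series}
Put $c_b=2^{-d}L^S(1-b,\chi)$. Since $r\ne1$, this sequence converges:
\begin{equation}\label{E:cb}
c_b\to2^{-d}L_p(r,\chi)\prod_{\mathfrak q\in S}(1-\chi(\mathfrak q)\N\mathfrak q^{-r}).
\end{equation}

\begin{prop}\label{P:RS}
We have $\lim\cL_1=\lim c_b\cdot\lim\varkappa_aL^S(a,\varepsilon\chi)$.
\end{prop}
\begin{proof}
Let $\fn$ be an ideal with support $S$, divisible by the conductors of $\chi$ and $\varepsilon$. Let $\cK_1\subset\SL_2(\A_f)$ be the stabilizer of the row lattice $\fd\oplus O$. Let $\cK_0\subset\cK_1$ be the subgroup with lower left entry in $\fn\fd$. Write $d_g$ for the lower right entry of $g\in\cK_0$, write $B$ for the upper triangular group, and put $m(t)=\mathrm{diag}(t,t^{-1})$.

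Let $G$ be the Eisenstein series of weight $a$ whose defining section is supported on $B(\A_f)\cK_0$ and takes the value $\varepsilon\chi(t)|t|^a(\varepsilon\chi)^{-1}(d_g)$ at $m(t)g$. This section is also the constant term of $G$. For a suitable fixed $\Phi_0$ we have $G=G_a(\varepsilon\chi,\Phi_0)/\varkappa_aL^S(a,\varepsilon\chi)$. So $G$ is bounded by Lemma \ref{L:limits}(2).

Let $G'$ be the Eisenstein series of weight $b$ and character $\chi(d_g)$ on $\cK_0$ with
\[a(0,G',m(t))=c_b\,\chi^{-1}(t)|t|^b,\qquad a(\xi,G',m(t))=\chi^{-1}(t)|t|^b\,s(\xi t^2O),\]
where $s(\mathfrak m)=\sum\chi(\mathfrak a)\N\mathfrak a^{b-1}$, summed over $\mathfrak a\mid\mathfrak m$ prime to $\fn$ (\cite[\S6]{DR}, \cite[Proposition 2.1]{DDP}). It is bounded by \eqref{E:cb}. Finally, regard $P_w=P_w(\tau,\fd\oplus O)$ as a $\cK_1$-invariant form. Its constant term at $m(t)$ is $|t|^w$.

\emph{A cusp form.} For $\mu\in\fD^{-1}/O_K$, let $\varphi_\mu$ be the characteristic function of $\mu+\widehat O_K$. These functions form an orthonormal basis of a unitary representation of $\cK_1$. The group $\cK_0$ acts on both $\varphi_0$ and $GG'$ through $\varepsilon(d_g)$. For $\varphi$ in the span of the $\varphi_\mu$, put
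\[D_\varphi=\sum_{g\in\cK_1/\cK_0}(\varphi,\omega(g)\varphi_0)\;g(GG')\;-\;c_bP_w\theta_0(\varphi).\]
The map $\varphi\mapsto D_\varphi$ is $\cK_1$-equivariant. At $m(t)$, only the trivial coset contributes to the constant term of the sum. So both parts of $D_\varphi$ have constant term $c_b\varphi(0)\varepsilon(t)|t|^{w+1}$ there. Since $\SL_2(\A_f)=B(\A_f)\cK_1$, the form $D_\varphi$ is cuspidal. It is also bounded. Pair $D_{\varphi_\mu}$ with $\theta_w(\varphi_\mu)$ and sum over $\mu$. Proposition \ref{P:bounded} shows that
\begin{equation}\label{E:bounded}
(I_1-c_bI_2)/P^2\ \text{ is bounded},
\end{equation}
where
\[I_1=[\cK_1:\cK_0]\langle GG',\theta_w(\varphi_0)\rangle,\qquad I_2=\sum_\mu\langle P_w\theta_0(\varphi_\mu),\theta_w(\varphi_\mu)\rangle.\]

\emph{Unfolding.} We unfold $G$ in $I_1$ and $P_w$ in $I_2$, using
\[\theta_w(\varphi)(\tau,m(t))=\varepsilon(t)|t|\sum_\alpha\varphi(t\alpha)\alpha^w\e(\alpha\bar\alpha\tau).\]
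In both cases the characters of $t$ and the modulus $|t|^{-2}$ multiply to $|t|^w$. The archimedean integral is $(\Gamma(w)/(4\pi)^w)^d(\alpha\bar\alpha)^{-w}$. Put $C_w=c_0(\Gamma(w)/(4\pi)^w)^d$, where $c_0\ne0$ depends only on the Haar measure. Then
\[I_1=C_w\sum_{(\ft,\alpha)}\N\ft^{-w}\alpha^{-w}s(\alpha\bar\alpha\ft^2),\qquad I_2=C_w\sum_{(\ft,\alpha,\beta)}\N\ft^{-w}\alpha^{-w}.\]
Both sums are taken modulo $F^\times$. In the first, $\alpha\neq0$ and $\alpha\ft\subset O_K$. In the second, $\alpha\ft,\beta\ft\subset\fD^{-1}$, $(\alpha-\beta)\ft\subset O_K$ and $\alpha\bar\alpha=\beta\bar\beta\neq0$.

The conditions in $I_2$ say that $x\mapsto\alpha x-\beta\bar x$ has rank one over $F$ and maps $O_K$ into $\ft^{-1}O_K$. Such a map has the form $x\mapsto\xi\Tr_{K/F}(\xi'x)$, with $\alpha=\xi\xi'$. The integrality condition becomes $\ft\subset\ft_\xi\ft_{\xi'}$, where $\ft_\xi$ is formed with the lattice $O_K$ and $\ft_{\xi'}$ with $\fD^{-1}$. Hence
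\begin{equation}\label{E:I2}
I_2=C_w\zeta_F(w)P(O_K)P(\fD^{-1}).
\end{equation}

In $I_1$, each integral ideal $\mathfrak A\in\mathscr P$ arises as $\alpha\ft O_K$ from the same number $c_K$ of pairs. Moreover $\N\ft^{-w}\alpha^{-w}=\psi(\mathfrak A)\N\mathfrak A^{-w/2}$. A comparison of Euler factors gives
\[\sum_{\mathfrak A\subset O_K}\psi\eta(\mathfrak A)\,s(\N_{K/F}\mathfrak A)\,\N\mathfrak A^{-w/2}=\frac{L(w/2,\psi\eta)\,L^S(a-w/2,\psi\eta\chi_K)}{L^S(a,\varepsilon\chi)}.\]
Let $\mathfrak b$ run over representatives of $\mathscr H$ prime to $p$. Splitting the Dirichlet series into classes gives
\[c_KL(w/2,\psi\eta)=\zeta_F(w)\sum_{\mathfrak b}\psi\eta(\mathfrak b)\N\mathfrak b^{-w/2}P(\mathfrak b^{-1}).\]
Averaging over $\eta$, we find
\[\frac{I_1}{C_w\zeta_F(w)P^2}=\frac1{\#\mathscr H}\sum_{\eta,\mathfrak b}\eta(\mathfrak b)\cdot\frac{\psi(\mathfrak b)P(\mathfrak b^{-1})}{\N\mathfrak b^{w/2}P}\cdot\frac{\cL_\eta}{\varkappa_aL^S(a,\varepsilon\chi)}.\]
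The middle factor tends to $1$ by \eqref{E:ratio}. The last factor converges by Lemmas \ref{L:toric} and \ref{L:limits}(2). By orthogonality, only $\eta=1$ survives in the limit.

Finally, $|C_w\zeta_F(w)|_p\to\infty$ by Lemma \ref{L:limits}(1). Divide \eqref{E:bounded} by $C_w\zeta_F(w)$ and use \eqref{E:I2}. We obtain $\cL_1/\varkappa_aL^S(a,\varepsilon\chi)-c_b\to0$.
\end{proof}

\begin{thm}\label{T:toric}
For all $K$, $\Sigma$, $\Phi$ and $h$ as in \S\ref{SS:toric},
\[\int_{[K]}\cE_r(z_0,th)\,dt=\mathsf C\int_{[K]}E_r(z_0,th)\,dt,\qquad\mathsf C=2^{-d}\prod_{\fp\mid p}(1-\chi(\fp)^{-1}\N\fp^{r-1})\frac{L_p(r,\chi)}{L(r,\chi)}.\]
\end{thm}
\begin{proof}
Combine Lemma \ref{L:toric}, Proposition \ref{P:RS}, Lemma \ref{L:limits}(2) and \eqref{E:cb}. Use that $\varepsilon(\fp)=1$ and $L^S(r,\chi_K)=L^S(r,\chi)L^S(r,\varepsilon\chi)$. The Euler factors at $S$ cancel.
\end{proof}

What matters below is that $\mathsf C$ does not depend on $K$.

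\section{Trace formulae and the factorization}
Throughout this section $\min k_\sigma\ge r+3$. We fix a neat level $\cK$ for which $E_r$ and $\cE_r$ are invariant, and a Hecke operator $T=[\cK g\cK]$ with $g\in\cG$.

\subsection{Fixed points}
For $n\ge1$, let $\mathscr C_n$ be the set of conjugacy classes, modulo $O_+^\times$, of elements $\gamma\in\GL_2(F)$ such that
\[\operatorname{tr}\gamma\in O_p^\times,\qquad\det\gamma\in p^nO_p^\times,\qquad K=F(\gamma)\text{ is a CM field}.\]
For such $\gamma$, the primes above $p$ split in $K$ and $O_p[\gamma]=O_{K,p}$. The embeddings under which $\gamma$ is a $p$-adic unit form a $p$-ordinary CM type $\Sigma$. We choose $z_0$ for $(K,\Sigma)$ as in \S\ref{SS:toric}, so that $\gamma\in K^\times\subset\GL_2(F)$. Write $\lambda_\sigma=\sigma(\gamma)$ for $\sigma\in\Sigma$. Then $\lambda_\sigma$ is a unit and $\bar\lambda_\sigma$ has valuation $n$. Hence
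\[c(\gamma)=p^{-n(d+|v|)}(\det\gamma)^v\prod_\sigma\frac{\lambda_\sigma^{k_\sigma}}{1-\lambda_\sigma/\bar\lambda_\sigma}\]
is a $p$-adic unit.

Let $\mathscr F_n$ be the set of pairs $(x,g')$, where $x$ is an ordinary $\cO$-point of the tower $\varprojlim Y_\cK$, $g'\in\cG$ and $xg'=\Fr^n(x)$. The group $\cG$ acts by $(x,g')h=(xh,h^{-1}g'h)$. Such a pair gives a quasi-endomorphism $\gamma$ of the abelian variety $x$ which, at $p$, lifts the $n$-th power of Verschiebung. So $\gamma\in\mathscr C_n$, and $\gamma$ acts on the Lie algebra by units. The converse is clear. Therefore $\mathscr F_n$ is the disjoint union of the $\cG$-orbits
\[\{((z_0,h),h^{-1}\gamma h):h\in\GL_2(\A^p)\},\qquad\gamma\in\mathscr C_n.\]
Put
\[\mathrm{Fix}(\gamma)=(K^\times\cap O_{K,p}^\times)\bs\{h\in\GL_2(\A^p):h^{-1}\gamma h\in\cK g\cK\}/\cK.\]
This set is finite, and it is empty for all but finitely many $\gamma\in\mathscr C_n$. It is a union of $(\A_K^p)^\times$-orbits. Since $E_r$ and $\cE_r$ are invariant under the centre, Theorem \ref{T:toric} gives
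\begin{equation}\label{E:orbits}
\sum_{h\in\mathrm{Fix}(\gamma)}\cE_r(z_0,h)=\mathsf C\sum_{h\in\mathrm{Fix}(\gamma)}E_r(z_0,h).
\end{equation}

\subsection{The $p$-adic trace formula}
\begin{prop}\label{P:padic}
Let $\mathcal F\in A_\cK$ vanish at the cusps. For each $m$ and all sufficiently large $n$,
\[\Tr(U^n\mathcal FT\mid V_k)\equiv\sum_{\gamma\in\mathscr C_n}c(\gamma)\sum_{h\in\mathrm{Fix}(\gamma)}\mathcal F(z_0,h)\pmod{p^m}.\]
\end{prop}
\begin{proof}
\emph{Step 1: localization.} Put $\cK'=\cK\cap g\cK g^{-1}$. For $\phi\in A_{\cK'}$ define $B_\phi(f)=U^n\Tr_{\cK'/\cK}(\phi\cdot gf)$. For $\phi'\in A_\cK$ we have
\[B_\phi\circ\phi'=B_{\phi\cdot g\phi'},\qquad\phi'\circ B_\phi=B_{\phi\cdot\Fr^{n*}\phi'}.\]
These two operators have the same trace. So $\phi\mapsto\Tr B_\phi$ vanishes on the closed ideal generated by the elements $g\phi'-\Fr^{n*}\phi'$. This ideal defines the fixed point scheme. Away from the finitely many cusps, $g$ is \'etale and $d\Fr\equiv0\pmod p$, so the fixed point scheme is \'etale there. Its ring is therefore $\prod_y\cO\times R$, where $y$ runs over $\bigsqcup_\gamma\mathrm{Fix}(\gamma)$ and $R$ is supported at cusps. Thus
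\[\Tr B_\phi=\sum_yc_\cK(y)\phi(y)+t_R(\phi)\]
for certain $c_\cK(y)\in\cO$ and a functional $t_R$ factoring through $R$. As $g$ varies, the points $y$ run over $\mathscr F_n/\cK$.

\emph{Step 2: $c_\cK(y)$ depends only on $\gamma$.} Consider operators $U^n\int_\cG\phi_{g'}\cdot g'\,dg'$, where $g'\mapsto\phi_{g'}$ is a locally constant, compactly supported function with values in $\bigcup_\cK A_\cK$. Their traces do not depend on the level used to compute them, and are invariant under conjugation by $\cG$.

Choose $\phi$ whose image in $\prod_y\cO\times R$ is the idempotent at $y$. Then $\mathrm{vol}(\cK)B_\phi$ is an operator of this kind, with trace $\mathrm{vol}(\cK)c_\cK(y)$. At a smaller level $\cK''$, the function $\phi$ pulls back to the sum of the idempotents at the points $y''$ above $y$. Hence
\[\mathrm{vol}(\cK)c_\cK(y)=\sum_{y''}\mathrm{vol}(\cK'')c_{\cK''}(y'').\]
So $y\mapsto\mathrm{vol}(\cK)c_\cK(y)$ is a finitely additive $\cG$-invariant measure on $\mathscr F_n$. On the orbit attached to $\gamma$, neat subgroups act freely, so this measure is a multiple of the Haar measure. Therefore $c_\cK(y)=c'(\gamma)$ is independent of $y$ and $\cK$.

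\emph{Step 3: $c'(\gamma)=c(\gamma)$.} We may compute $c'(\gamma)$ with $g=\gamma$ and any small $\cK$. Choose $\cK$ so that all elements of $\cK\gamma\cK$ are elliptic at some prime inert in $K$. Then no cusp is fixed, so $R=0$. Only finitely many totally elliptic classes that are integral at $p$, with determinant in $p^nO_p^\times$, meet $\cK\gamma\cK$. Shrinking $\cK$, we may assume that $\gamma$ is the only one. Then
\[\Tr(U^nT\mid V_k)=N_0\,c'(\gamma),\qquad N_0=\#\mathrm{Fix}(\gamma)\ge1.\]
By (a) and (c), this is congruent modulo $p^m$ to the trace of $T(p^n)T$ on classical cusp forms of weight $k'=k+j(p-1)p^{m-1}$, for $j\gg0$. For an operator supported on elliptic elements, the Selberg trace formula \cite{Shi} is the sum of the holomorphic Lefschetz terms at the fixed points. It gives
\[N_0\,p^{-n(d+|v|)}(\det\gamma)^v\prod_\sigma\Big(\frac{\lambda_\sigma^{k'_\sigma}}{1-\lambda_\sigma/\bar\lambda_\sigma}+\frac{\bar\lambda_\sigma^{k'_\sigma}}{1-\bar\lambda_\sigma/\lambda_\sigma}\Big).\]
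For large and sufficiently divisible $j$, this is congruent to $N_0c(\gamma)$ modulo $p^m$. Since $m$ is arbitrary, $c'(\gamma)=c(\gamma)$.

\emph{Step 4: the cusps.} Return to the given $\cK$ and $g$. As $T$ commutes with $U$, we have $\Tr(U^n\mathcal FT)=\Tr(U^nT\mathcal F)=\Tr B_{g\mathcal F}$. At the point $h\in\mathrm{Fix}(\gamma)$, the function $g\mathcal F$ takes the value $\mathcal F(z_0,\gamma h)$, and $h\mapsto\gamma h$ permutes $\mathrm{Fix}(\gamma)$. It remains to show that $g\mathcal F$ vanishes in $R/p^m$.

Let $\mathfrak c\subset A_\cK$ be the ideal of the cusps. Then $\Fr^*\mathfrak c\subset\mathfrak c^p+p\mathfrak c$. Also, $\mathfrak c$ and $g\mathfrak c$ generate ideals with the same radical in $A_{\cK'}/p^m$. So for large $n$ we have $\Fr^{n*}\mathfrak c\subset(g\mathfrak c)^2$ in that ring. The ideal of $R/p^m$ generated by $g\mathfrak c$ is also generated by $\Fr^{n*}\mathfrak c$. It is thus equal to its square. Being nilpotent, it is zero.
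\end{proof}

\subsection{The complex trace formula}
Let $M$ be the endomorphism of $S_k(\cK I)$ given by multiplication by $E_r$ followed by orthogonal projection.

\begin{prop}\label{P:complex}
We have
\[\Tr(U^nMT\mid S_k(\cK I))=\sum_{\gamma\in\mathscr C_n}W(\gamma)\sum_{h\in\mathrm{Fix}(\gamma)}E_r(z_0,h),\]
where $W(\gamma)-c(\gamma)\to0$ as $n\to\infty$, uniformly in $\gamma\in\mathscr C_n$.
\end{prop}
\begin{proof}
Let $\phi$ be $p^{-n(d+|v|)}$ times the characteristic function of $\cK g\cK\times I\,\mathrm{diag}(p^n,1)I$. The trace is the integral of $E_r$ against the diagonal of the kernel of $TU^n$. That diagonal is $\sum_\gamma\phi(h^{-1}\gamma h)k_\gamma(z)$, where $\gamma$ runs over $\GL_2(F)^+/O_+^\times$ and
\[k_\gamma(z)=\prod_\sigma\frac{k_\sigma-1}{4\pi}\cdot(\det\gamma)^vj(\gamma,\gamma^{-1}z)^k\Big(\frac{z-\bar z}{\gamma^{-1}z-\bar z}\Big)^k.\]
Every $\gamma$ that occurs has trace $t\in O_p^\times$ and determinant in $p^nO_p^\times$. In particular $t\ne0$ and $\Delta=t^2-4\det\gamma\neq0$.

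We unfold $E_r$. Its section at each real place is $|y|^r\operatorname{sgn}(y)^{r-1}=y^r\operatorname{sgn}(y)$. We first check that the terms with $\gamma\notin B(F)$ converge absolutely. Let $H=\N y$ be the height on a Siegel set. For any exponent $2+\epsilon$ in place of the $k_\sigma$, the sum of the $|k_\gamma|$ is $O(H)$. If $\gamma\notin B(F)$, the norm of its lower left entry is bounded below. So the sum over such $\gamma$, in weight $k$, is $O(H^{3+\epsilon-\min k_\sigma})$. The leading term of the Eisenstein series is $O(H^r)$, and the absolute values of the others sum to $O(H^{1-r})$. The integral in question is thus dominated by
\[\int_1^\infty(H^{r+3+\epsilon-\min k_\sigma}+H^{2-r})H^{-2}dH<\infty.\]

\emph{Terms with $\gamma\in B(F)$.} The diagonal entries of $\gamma$ are distinct. Summing over the upper right entry and integrating over the unipotent group therefore produces a factor $\int_\R(c_1x+c_2+ity)^{-k_\sigma}dx$ with real $c_1\ne0$ and $c_2$. This integral is zero.

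\emph{Terms with $\gamma\notin B(F)$ and $\Delta_\sigma>0$ for some $\sigma$.} The elements outside $B(F)$ with a given characteristic polynomial form one $B(F)$-conjugacy class, with central stabilizer. Their contribution is a product of local integrals. The factor at $\sigma$ is a multiple of
\[\iint_{\R^2}\frac{\operatorname{sgn}(y)\,y^{k_\sigma+r-2}\,dx\,dy}{(x^2+y^2+ity-\Delta/4)^{k_\sigma}}=\text{const}\cdot\int_\R\frac{\operatorname{sgn}(y)\,y^{k_\sigma+r-2}\,dy}{(y^2+ity-\Delta/4)^{k_\sigma-1/2}},\]
with the principal branch of the square root. The quadratic polynomial crosses the negative real axis only at $y=0$. So the factor $\operatorname{sgn}(y)$ makes the integrand analytic along $\R$. The two roots $-i(t/2\pm\sqrt{\det\gamma})$ lie in the same half plane, and the integrand is $O(|y|^{r-1-k_\sigma})$. Closing the contour in the other half plane gives zero.

\emph{The remaining terms.} These are the classes $\gamma\in\mathscr C_n$. They do not meet $B(F)$, so we can fold the Eisenstein series back. The condition at $p$ says that $\Lambda_h$ is an $O_{K,p}$-lattice and that the Iwahori structure is the unit eigenline of $\gamma$. This defines a single $K_p^\times$-orbit, with stabilizer $O_{K,p}^\times$. So the contribution of $\gamma$ is
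\[p^{-n(d+|v|)}\sum_{h\in\mathrm{Fix}(\gamma)}\int_{(\C\smallsetminus\R)^d}k_\gamma(z)E_r(z,h)\,d\mu.\]
We compute at one place, near the fixed point at which $j(\gamma,z)=\lambda$. In the disc coordinate $\zeta$ centred there,
\[k_\gamma=\frac{k-1}{4\pi}(\det\gamma)^v\lambda^k\Big(\frac{1-|\zeta|^2}{1-u|\zeta|^2}\Big)^k,\qquad u=\lambda/\bar\lambda.\]
Put $X=|\zeta|^2/(1-|\zeta|^2)$. The radial average of $E_r$ is its value at the centre times the Legendre polynomial $\sum_{j<r}\binom{r-1}j\binom{r-1+j}jX^j$. Moreover
\[(k-1)\int_0^\infty\frac{X^j\,dX}{(1+(1-u)X)^k}=\binom{k-2}j^{-1}(1-u)^{-j-1}.\]
So the local integral is $(\det\gamma)^v\lambda^kH_k(u)$ times the value of $E_r$ at the centre, where
\[H_k(u)=\sum_{j=0}^{r-1}\binom{r-1}j\binom{r-1+j}j\binom{k-2}j^{-1}(1-u)^{-j-1}.\]
Conjugating one coordinate of $z$ multiplies $E_r$ by $(-1)^{r-1}$. Summing over the $2^d$ components, we get the stated formula with
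\[W(\gamma)=p^{-n(d+|v|)}(\det\gamma)^v\prod_\sigma\Big(\lambda_\sigma^{k_\sigma}H_{k_\sigma}(\lambda_\sigma/\bar\lambda_\sigma)+(-1)^{r-1}\bar\lambda_\sigma^{k_\sigma}H_{k_\sigma}(\bar\lambda_\sigma/\lambda_\sigma)\Big).\]
Since $\lambda_\sigma$ is a unit and $\bar\lambda_\sigma$ has valuation $n$, the term $j=0$ of the first summand dominates $p$-adically. Thus $W(\gamma)=c(\gamma)(1+O(p^n))$, with a constant depending only on $k$ and $r$.
\end{proof}

\subsection{Proof of Theorem A}
The values of $\cE_r$ at ordinary points are bounded. So \eqref{E:orbits} and Propositions \ref{P:padic} and \ref{P:complex} give
\[\Tr(U^n\cE_rT\mid V_k)-\mathsf C\Tr(U^nMT\mid S_k(\cK I))\to0\qquad(n\to\infty).\]
Let $n$ run through the factorials. We obtain $\Tr(e\cE_rT)=\mathsf C\Tr(eMT)$ on $eS_k(\cK I)$, for every Hecke operator $T$ away from $p$. By strong multiplicity one, this space is a sum of pairwise non-isomorphic simple Hecke modules, one for each ordinary representation. Any endomorphism of the summand attached to $\pi$, extended by zero, is therefore induced by some $T$. It follows that
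\begin{equation}\label{E:block}
e(\cE_rf^\alpha)\ \text{ and }\ \mathsf C\,eMf^\alpha\ \text{ have the same $\pi$-component.}
\end{equation}

It remains to compute the effect of stabilization. Fix $\fp$, drop it from the notation, and put $q=\N\fp$ and $X=\chi(\fp)^{-1}q^r$. The Hecke eigenvalue of $E_r$ at $\fp$ is $X+q/X$. Let $f,f'$ be spherical at $\fp$ and arbitrary at the other primes. Averaging over $\GL_2(O_\fp)$ shows that $\langle E_rVf,f'\rangle$, $\langle E_rf,Vf'\rangle$ and $\langle E_rVf,Vf'\rangle$ are equal to $\langle E_rf,f'\rangle$ multiplied by
\[\frac{q^{1/2}(\alpha^{-1}+\beta^{-1})}{q+1},\qquad\frac{q^{1/2}(\alpha+\beta)}{q+1},\qquad\frac{X+q/X}{q+1},\]
respectively. The same formulae hold with the constant function $1$ in place of $E_r$ and with $X=1$. They show that the functional
\[\ell_\fp(x)=\langle x,f'\rangle-q^{1/2}\beta^{-1}\langle x,Vf'\rangle\]
kills the non-ordinary vector $(1-q^{-1/2}\alpha V)f$. They also give
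\[\ell_\fp\big(E_r\cdot(1-q^{-1/2}\beta V)f\big)=\frac{X+q/X-\rho-q/\rho}{q+1}\,\langle E_rf,f'\rangle.\]
The ratio of this factor to its value at $X=1$ is
\[c_\fp=\frac{(1-\rho/X)(1-\rho X/q)}{(1-\rho)(1-\rho/q)}.\]
Apply this at each $\fp\mid p$ in turn. The $\pi$-component of $eMf^\alpha$ is then $f_1^\alpha$, where $\langle f_1,f'\rangle=\prod_\fp c_\fp\cdot Z(r)$. By \eqref{E:block},
\begin{equation}\label{E:final}
Z_p(r)=\mathsf C\prod_{\fp\mid p}c_\fp\cdot Z(r)=2^{-d}\,\mathfrak E(r)\,L_p(r,\chi)\,\frac{Z(r)}{L(r,\chi)}.
\end{equation}
Now substitute \eqref{E:Z} and
\[\Lambda(r,\pi\times\pi^\vee\otimes\chi)=\prod_\sigma\Gamma_\C(r)\Gamma_\C(r+k_\sigma-1)\cdot L(r,\chi)L(r,\Ad\pi\otimes\chi).\]
By \eqref{E:Ad}, this gives $Z_p(r)=Q(r)L_p(r,\chi)L_p(\Ad\pi\otimes\chi,r)$, which is Theorem A.\qed

\medskip
In families, the data $f,f'$ are chosen $\Lambda$-adically. The factor $Q$ then appears on both sides, as it does for the imprimitive $L$-functions in \cite{AL}.

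\begin{cor}\label{C:family}
Assume Leopoldt's conjecture for $F$ and $p$. Let $\mathbf I$ be an ordinary or nearly ordinary Hida family over $F$ in which the classical points unramified at $p$, with $\min k_\sigma$ above any given bound, are Zariski dense. Then $Z_p(s)/L_p(s,\chi)$ is the unique meromorphic function on $\operatorname{Spec}\mathbf I\times\cW_\chi$ that takes the value $Q(r)L_p(\Ad\pi\otimes\chi,r)$ at the points $(\pi,r)$ of Theorem A outside a proper closed subset. In other words, Conjecture \ref{C:main} holds for $\mathbf I$.
\end{cor}
\begin{proof}
The function $Z_p$ is meromorphic by Hida's construction, and $L_p(s,\chi)$ does not vanish identically on any component of $\cW_\chi$. The integers $r\ge2$ in $\cW_\chi$ are Zariski dense in it. For each such $r$, the points $\pi$ with $\min k_\sigma\ge r+3$ are dense in $\operatorname{Spec}\mathbf I$. The assertion now follows from \eqref{E:final}.
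\end{proof}

\section{Comparison with Dasgupta's formula}\label{S:comparison}
For $F=\Q$, Leopoldt's conjecture is trivial, and the argument above gives a proof of the factorization in \cite{Das} that uses no motivic classes. Our functions are normalized differently from those of \cite{Das,AL} by elementary factors. In particular, the constant $2^{-d}$ in \eqref{E:Ad} is the one in the constant term $2^{-d}L(1-b,\chi)$ of an Eisenstein series.

The constants in \eqref{E:final} can be tested directly. Take $p=11$, $r=3$ and $\chi=1$. Let $\Phi$ be the characteristic function of $\widehat\Z^2$. Let $f=\Delta=\sum\tau(n)q^n$, and let $f'$ be the multiple of $\Delta$ with $\langle f,f'\rangle=1$.

Zagier's formula \cite{Zag} gives $Z(3)/\zeta(3)=1/7$. Modulo $11$ we have $\mathfrak E(3)\equiv1$ and $L_p(3,1)\equiv\zeta(-7)=1/240$. So the right side of \eqref{E:final} is congruent to $1/3360\equiv9$.

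On the other side, $\cE_3\equiv\sum n^7\sigma_5(n)q^n\pmod{11}$. The form $\Delta\cE_3$ has filtration at most $102$, so $U(\Delta\cE_3)$ has filtration at most $12$ and is a multiple of $\Delta$. Since $\tau(11)\equiv1$, we get
\[Z_p(3)\equiv\sum_{n=1}^{10}\tau(11-n)\,n^7\sigma_5(n)\equiv9\pmod{11},\]
in agreement with Theorem A.

\end{document}
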